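# Counterexamples to the Dunfield–Friedl–Jackson genus conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dunfield, Friedl and Jackson conjectured that the hyperbolic torsion polynomial of a hyperbolic knot of genus $g$ in $S^3$ has degree $4g-2$. We disprove this. For every $g\ge 6$ we construct a hyperbolic knot of genus $g$ whose polynomial has degree at most $4g-2-4\lfloor g/6\rfloor$. The same bound holds on the whole canonical component of the character variety. We prove similar results for the symmetric powers of the holonomy and their deformations in $SL(N,\mathbb C)$.

## 1. Introduction

Let $K\subset S^3$ be a knot of genus $g\geq 1$, with exterior $X$ and group $\pi$. A representation $\rho:\pi\to GL(N,\mathbb C)$ has a twisted Alexander polynomial $\Delta_{K,\rho}(t)$, taken here in the sense of Wada [Wa]. Friedl and Kim [FK] proved that
$$\deg\Delta_{K,\rho}\le N(2g-1).$$
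If $K$ is hyperbolic, its holonomy lifts to a representation $\rho_0:\pi\to SL(2,\mathbb C)$. The *hyperbolic torsion polynomial* $\mathcal T_K$ is $\Delta_{K,\rho_0}$, suitably normalized.

**Conjecture** (Dunfield–Friedl–Jackson [DFJ, Conjecture 1.4], genus part). *Every hyperbolic knot $K\subset S^3$ satisfies $\deg\mathcal T_K=4g(K)-2$.*

They also made a weaker conjecture [DFJ, Conjecture 1.7]. Its genus part says that the degree is $4g-2$ at a generic point of the *canonical curve*, the component of the character variety containing the character of $\rho_0$.

### Previous results

- Dunfield, Friedl and Jackson verified the conjecture numerically for all 313,209 hyperbolic knots with at most 15 crossings. They also found numerically that the analogous statement for the adjoint representation fails for 8,252 of these knots.
- Kim and Morifuji [KM, Theorem 4.3] showed that the character variety of a 2-bridge knot has a curve component on which the generic degree is $4g-2$.
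- Morifuji [Mo] proved the conjecture for twist knots, and Morifuji and Tran [MT] proved it for further 2-bridge knots.
- The strongest result I know is due to Agol and Dunfield [AD]. They proved the conjecture for libroid knots, which include fibered knots, 2-bridge knots and special arborescent knots.
- Friedl and Vidussi [FV] showed that *some* representation, of uncontrolled dimension, always detects the genus.

To my knowledge, no counterexample to either conjecture was known.

### New results

**Theorem A.** *For every $g\ge6$ there is a hyperbolic knot $K\subset S^3$ of genus $g$ with*
$$\deg \mathcal T_K\le 4g-2-4\lfloor g/6\rfloor .$$
*The same bound holds at every point of the canonical curve. Hence Conjectures 1.4 and 1.7 of [DFJ] are false.*

This is a special case of the next theorem. For $N\ge2$ put $\rho_N=\mathrm{Sym}^{N-1}\circ\rho_0:\pi\to SL(N,\mathbb C)$.

**Theorem B.** *Let $n\ge2$, $j\ge1$ and $k\ge1$ be integers, with $n$ or $k$ odd. There is a hyperbolic knot $K\subset S^3$ with period $n$ and genus*
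$$g=n(n-1)j+\tfrac12(n-1)(k-1) \tag{1}$$
*that has the following property. Let $N\ge2$, and let $r\in\{0,\dots,n-1\}$ be the residue of $N$ modulo $n$. Then*
$$\deg\Delta_{K,\rho}\le N(2g-1)-2j\,r(n-r) \tag{2}$$
*for $\rho=\rho_N$, and for every $\rho$ in an irreducible component of $\mathrm{Hom}(\pi,SL(N,\mathbb C))$ that contains $\rho_N$.*

In particular, given $N_0$, the choice $n>N_0$ yields a single knot whose genus is detected by none of $\rho_2,\dots,\rho_{N_0}$.

### The method

Kim and Morifuji treat the coefficients of $\Delta_{K,\rho}$ as regular functions of $\rho$, so that special representations control the degree on a whole component. They use a reducible representation, where the polynomial factors, to show that the top coefficient is not identically zero.

We use this principle to extend our degree bound to a whole component. The bound itself comes from a rotational symmetry of the knot, and our special representations are those compatible with it. For these, the twisted Alexander module splits into eigenspaces. We build knots for which this splitting forces the top coefficient to vanish, and we show that the special representations are Zariski dense in the canonical component.

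In the smallest case, $K$ has genus 6 and is invariant under a rotation of order 3. It bounds two invariant Seifert surfaces $R_1,R_2$ of genus 6, which meet the axis in 7 points and 1 point respectively. With coefficients in $\rho_0$, each surface has first homology of dimension 22. The rotation has eigenspaces of dimensions $(12,5,5)$ for $R_1$ and $(8,7,7)$ for $R_2$. Both spaces map equivariantly onto the twisted Alexander module, so that module has dimension at most $8+5+5=18<22$.

Section 3 proves this obstruction in general. Section 4 constructs the knots and proves that the two surfaces have minimal genus. Section 5 completes the proofs.

## 2. The degree

The degree of a nonzero Laurent polynomial is the difference between its highest and lowest exponents. We set $\deg(f_1/f_2)=\deg f_1-\deg f_2$ and $\deg0=-\infty$.

Fix a Wirtinger presentation of $\pi$ and one of its generators $\mu$, a meridian. Wada's invariant is
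$$\Delta_{K,\rho}(t)=\frac{\det M_\rho(t)}{\det(I-t\rho(\mu))}.$$
Here $M_\rho(t)$ is the Fox matrix with the column of $\mu$ deleted, evaluated by sending each generator $x$ to $t\rho(x)$.

The following lemma is the principle of [KM] described above. Compare [DFJ, Theorem 1.5].

**Lemma 2.1.** *For each integer $d\geq 0$, the set of $\rho\in\mathrm{Hom}(\pi,SL(N,\mathbb C))$ with $\deg\Delta_{K,\rho}\le d$ is Zariski closed.*

*Proof.* Write $\det M_\rho(t)=\sum_u a_u(\rho)t^u$. The $a_u$ are regular functions, and the denominator always has degree $N$. So the set is defined by the equations $a_ua_v=0$ for $u-v>d+N$. ∎

Let $X_\infty\to X$ be the infinite cyclic cover. Let $E$ denote the local system on $X$ defined by $\rho$, and also its pullbacks and restrictions.

By Kirk and Livingston [KL], $\Delta_{K,\rho}$ is, up to a unit, the quotient of the orders of the $\mathbb C[t^{\pm1}]$-modules $H_1(X_\infty;E)$ and $H_0(X_\infty;E)$. So if $\Delta_{K,\rho}\ne0$, both are finite-dimensional and
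$$\deg\Delta_{K,\rho}=\dim H_1(X_\infty;E)-\dim H_0(X_\infty;E). \tag{3}$$
Some conventions replace $\rho$ by its dual in this formula. This does not matter here, because the hypothesis and the bound of Proposition 3.1 are unchanged by dualizing.

## 3. The obstruction

Let $\sigma$ be a rotation of $S^3$ of order $n\geq2$ about an unknotted circle $A$. Let $K$ be a $\sigma$-invariant knot disjoint from $A$. Choose the exterior $X$ to be invariant and to contain $A$, and base $\pi$ at a point $p\in A$.

Then $\sigma$ induces an automorphism $\sigma_*$ of $\pi$ with $\sigma_*^n=\mathrm{id}$. Since $\sigma$ has no fixed point on $K$, it preserves the orientation of $K$. So $\sigma_*\mu$ is conjugate to $\mu$.

**Proposition 3.1.** *Suppose $K$ bounds connected $\sigma$-invariant Seifert surfaces $R_1,R_2$, both of genus $g$, which meet $A$ transversely in $k_1\ge k_2\ge1$ points respectively. Let $\rho:\pi\to GL(N,\mathbb C)$ be a representation, and suppose a matrix $P$ satisfies*
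$$P^n=I,\qquad \rho(\sigma_*\gamma)=P\rho(\gamma)P^{-1}\quad\text{for all }\gamma\in\pi. \tag{4}$$
*For each $n$-th root of unity $\zeta$, let $m_\zeta\geq 0$ be its multiplicity as an eigenvalue of $P$. Then*
$$\deg\Delta_{K,\rho}\le N(2g-1)-\frac{k_1-k_2}{2}\sum_{\zeta^n=1}\Big|m_\zeta-\frac Nn\Big| .$$

The eigenspace splitting used in the proof is familiar from the theory of periodic knots; see [HLN]. The new point is to compare two surfaces, one eigenspace at a time.

*Proof.* We may assume $\Delta_{K,\rho}\ne0$. All homology has coefficients in $E$.

**Step 1: the action.** Let $\tilde X$ be the universal cover, and let $\tilde\sigma$ be the lift of $\sigma$ that fixes the base point. Then $\tilde\sigma(\gamma x)=\sigma_*(\gamma)\tilde\sigma(x)$. By (4), the map
$$(x,v)\mapsto(\tilde\sigma x,Pv)$$
on $\tilde X\times\mathbb C^N$ descends to an action of $\mathbb Z/n$ on the local system $E$, both over $X$ and over $X_\infty$. Since $A$ is connected, parallel transport shows that the generator acts on the fibre over each point of $A$ by a conjugate of $P$.

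The induced map $\sigma_\infty$ of $X_\infty$ commutes with the deck group, because $\sigma$ acts trivially on $H_1(X;\mathbb Z)$. It therefore fixes every point over $p$. By path lifting, it fixes every point over $A$.

The map $\sigma_\infty$ permutes the lifts of $R_i$, and each lift contains a point over $A$. So each lift is invariant. Choosing one gives equivariant maps $H_q(R_i)\to H_q(X_\infty)$.

**Step 2: these maps are onto for $q=1$ and bijective for $q=0$.** This is a standard argument (compare [AD, §3]), which we include for completeness. The chosen lift $R$ of $R_i$ splits $X_\infty$ into connected halves $Y_+$ and $Y_-$.

The space $H_1(X_\infty)$ is finite-dimensional, so it is carried by a compact set. A deck transformation moves this set into either half. So both maps $H_1(Y_\pm)\to H_1(X_\infty)$ are onto. Given a class in $H_1(X_\infty)$, choose a preimage in each half. By Mayer–Vietoris, this pair comes from $H_1(R)$. This proves the claim for $q=1$.

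The space $H_0(X_\infty)$ is the quotient of $\mathbb C^N$ by the sum of the images of $\rho(\gamma)-I$, for $\gamma\in\pi_1X_\infty$. Finitely many $\gamma$ suffice. So there is a compact connected subcomplex $Z$ for which $H_0(Z)\to H_0(X_\infty)$ is bijective. After translating $Z$ into $Y_\pm$, this bijection factors through the surjection $H_0(Z)\to H_0(Y_\pm)$. Hence $H_0(Y_\pm)\to H_0(X_\infty)$ is bijective.

By the surjectivity on $H_1$, the Mayer–Vietoris sequence ends with
$$0\to H_0(R)\to H_0(Y_+)\oplus H_0(Y_-)\to H_0(X_\infty)\to0 .$$
So $\dim H_0(R)=\dim H_0(X_\infty)$, and the surjection $H_0(R)\to H_0(X_\infty)$ is bijective.

**Step 3: Euler characteristics.** A subscript $\zeta$ denotes the $\zeta$-eigenspace of the generator. Triangulate $R_i/\langle\sigma\rangle$ with the branch points among the vertices, and lift the triangulation to $R_i$.

There are $k_i$ fixed vertices. Each contributes $m_\zeta$ to the dimension of the $\zeta$-part of the twisted chain complex. All other cells lie in free orbits, and each free orbit contributes $N$. Counted with signs, the number of free orbits is $(1-2g-k_i)/n$. Put $e_\zeta=m_\zeta-N/n$. Since $H_2(R_i)=0$, we get
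$$\dim H_1(R_i)_\zeta-\dim H_0(R_i)_\zeta=\frac{N(2g-1)}n-k_ie_\zeta .$$

By Step 2, for both $i=1$ and $i=2$,
$$\dim H_1(X_\infty)_\zeta-\dim H_0(X_\infty)_\zeta\le\frac{N(2g-1)}n-k_ie_\zeta .$$
Use $i=1$ when $e_\zeta>0$ and $i=2$ otherwise, and sum over $\zeta$. Since $\sum e_\zeta=0$, the positive $e_\zeta$ sum to $\frac12\sum|e_\zeta|$ and the others sum to $-\frac12\sum|e_\zeta|$. The result now follows from (3). ∎

## 4. The knots

Fix $n,j,k$ as in Theorem B, and define $g$ by (1). Note that $g\ge2$.

**Theorem 4.1.** *There is a hyperbolic knot $K$ of genus $g$, invariant under a rotation $\sigma$ of order $n$ and disjoint from its axis, which bounds two connected invariant Seifert surfaces of genus $g$ meeting the axis transversely in $k+2nj$ and $k$ points respectively.*

The knot will be a sufficiently complicated invariant separating curve on an invariant Heegaard surface of $S^3$.

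### 4.1. An invariant Heegaard surface

Put $h=(n-1)j$ and $b=k+nj$.

Start with the open book of $S^3$ whose pages are disks. Let $\bar A$ be the closure, around the binding, of the $b$-strand braid $s_1s_2\cdots s_{b-1}$, where the $s_i$ are the standard generators. Then $\bar A$ is an unknot.

Take the connected sum of the binding with $h$ Hopf links, inside small balls that miss $\bar A$. This gives an open book of $S^3$ with binding $\bar c$ and connected page $\bar\Sigma$, where $\chi(\bar\Sigma)=1-h$. The unknot $\bar A$ is still transverse to the pages and meets each in $b$ points.

Two opposite pages form a closed surface $\bar F$ of genus $h$. Each side of $\bar F$ is a copy of $\bar\Sigma\times I$, with the intervals over $\partial\bar\Sigma$ collapsed, and meets $\bar A$ in $b$ vertical arcs. So $\bar A$ meets the oriented surface $\bar F$ in $b$ positive and $b$ negative points.

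Take the $n$-fold cyclic cover of $S^3$ branched over $\bar A$. It is again $S^3$, and its deck group is generated by a rotation $\sigma$ with axis $A$. Let $F$, $\Sigma$ and $c$ be the preimages of $\bar F$, $\bar\Sigma$ and $\bar c$. The surface $\Sigma$ is connected, since a branch point has only one preimage. Also
$$\chi(\Sigma)=n(1-h)-(n-1)b=1-2g .$$
The two sides $H_+,H_-$ of $F$ are copies of $\Sigma\times I$, collapsed in the same way. So they are handlebodies of genus $2g$. Since $F$ is the double of $\Sigma$ along $c$, the components of $c$ are essential and pairwise nonparallel in $F$.

Let $\mathcal D_\pm$ be the set of essential simple closed curves in $F$ that bound disks in $H_\pm$. Write $\iota$ for geometric intersection number. Both components of $F\setminus c$ are $\pi_1$-injective in both handlebodies. Therefore
$$\iota(c,\alpha)>0\quad\text{for every }\alpha\in\mathcal D_+\cup\mathcal D_- . \tag{5}$$

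Call a simple closed curve in $F\setminus A$ *admissible* if it cuts $F$ into two $\sigma$-invariant surfaces $R_1,R_2$ of genus $g$ that contain $k+2nj$ and $k$ points of $A$ respectively.

**Lemma 4.2.** *An admissible curve exists.*

*Proof.* Let $\ell=1$ if $k$ is odd, and $\ell=2$ if $k$ is even. Then $\ell\le k$, $\ell\equiv k\pmod 2$ and $\gcd(\ell,n)=1$.

Choose a disk $\bar R_1\subset\bar F$ whose boundary misses $\bar A$ and which contains exactly $nj+(k+\ell)/2$ positive and $nj+(k-\ell)/2$ negative points of $\bar A\cap\bar F$. This is possible because both numbers are at most $b$. The complementary surface $\bar R_2$ has genus $h$ and contains the remaining $k$ points.

The curve $\partial\bar R_1$ has linking number $\pm\ell$ with $\bar A$, so its preimage is connected. The preimages $R_i$ of $\bar R_i$ are connected, since each $\bar R_i$ contains a branch point. Finally,
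$$\chi(R_1)=n-(n-1)(k+2nj)=1-2g,$$
$$\chi(R_2)=n(1-2h)-(n-1)k=1-2g.$$
So both have genus $g$. ∎

### 4.2. Admissible curves far from both disk sets

Let $d$ denote distance in the curve graph of $F$. Let $\overline{\mathcal D}_\pm$ be the closure of $\mathcal D_\pm$ in the compact space $\mathcal{PML}(F)$ of projective measured laminations.

**Lemma 4.3.** *No measured lamination with support $c$ lies in $\overline{\mathcal D}_+\cup\overline{\mathcal D}_-$.*

*Proof.* This is the classical wave argument. We treat $H_+$; the other side is identical. Fix a hyperbolic metric on $F$ and represent curves by geodesics.

Among all systems of disjoint disks that cut $H_+$ into one ball, choose one whose boundary $\delta$ meets $c$ in the fewest points. Every component of $c$ meets $\delta$. Otherwise it would lie on the boundary of the ball and so belong to $\mathcal D_+$, contrary to (5). Thus $\delta$ cuts $c$ into finitely many arcs.

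Suppose that curves $\alpha_\nu\in\mathcal D_+$ converge projectively to a lamination with support $c$. After passing to a subsequence, they converge in the Hausdorff topology to a geodesic lamination that contains $c$. So $\alpha_\nu$ crosses $\delta$ for large $\nu$.

No leaf of the limit crosses $c$, so the angles at the points of $\alpha_\nu\cap c$ tend uniformly to zero. Hence, for large $\nu$, every arc of $\alpha_\nu\setminus\delta$ that meets $c$ is $C^1$-close to an arc of $c\setminus\delta$. Such an arc can be pushed off $c$ by a small isotopy that slides its endpoints along $\delta$. Fix such a $\nu$.

Choose a disk bounded by $\alpha_\nu$ that meets the disk system transversely and only in arcs. An outermost arc in this disk gives an arc $w$ of $\alpha_\nu\setminus\delta$ with both ends on the same side of one disk $D$ of the system. Geodesics form no bigons, so $w$ is not homotopic in $F$, rel endpoints, into $\partial D$. By the previous paragraph we may assume that $w$ misses $c$.

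The endpoints of $w$ divide $\partial D$ into arcs $u$ and $v$. The curves $w\cup u$ and $w\cup v$ are essential in $F$ and lie on the boundary of the ball. So they belong to $\mathcal D_+$, and by (5) each meets $c$. Since
$$|u\cap c|+|v\cap c|=|\partial D\cap c|,$$
each meets $c$ in fewer points than $\partial D$ does.

One of these two curves, pushed slightly off $D$, separates the two copies of $D$ on the boundary of the ball. Replace $D$ by the disk that this curve bounds in the ball. The new system again cuts $H_+$ into one ball, and it meets $c$ in fewer points. This is a contradiction. ∎

**Lemma 4.4.** *There is an admissible curve $K$ with $d(K,\mathcal D_+\cup\mathcal D_-)>2g+1$.*

*Proof.* We use the following standard facts [FLP]. Let $f$ be a pseudo-Anosov homeomorphism of $F$ with attracting lamination $\lambda$.

1. For every essential simple closed curve $\gamma$, we have $f^m(\gamma)\to\lambda$ in $\mathcal{PML}(F)$.
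2. A measured lamination that has zero intersection number with $\lambda$ is a multiple of $\lambda$.
3. Let $T=\prod T_{c_i}^{a_i}$ be a product of positive powers of the Dehn twists about all the components $c_i$ of $c$. Then $T^s\lambda\to\sum a_i\,\iota(\lambda,c_i)\,c_i$ projectively as $s\to\infty$.

We first choose $f$ and $T$ compatibly with $\sigma$. Take a pseudo-Anosov homeomorphism of $\bar F$ with the points of $\bar A\cap\bar F$ marked. A finitely generated group has only finitely many subgroups of index $n$, so some power lifts to a homeomorphism $f$ of $F$. A marked point with $q\geq1$ prongs lifts to a point with $nq\ge2$ prongs. So $f$ is pseudo-Anosov on the closed surface $F$.

The $n$-th power of the product of the twists about the components of $\bar c$ lifts to a map $T$ as in fact 3. Being lifts, $f$ and $T$ normalize $\langle\sigma\rangle$ and preserve $A\cap F$. So they carry admissible curves to admissible curves. The images can be smoothed by an equivariant isotopy.

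By fact 2, the limit in fact 3 has support $c$. By Lemma 4.3 we can therefore fix $s$ with
$$\lambda':=T^s\lambda\notin\overline{\mathcal D}_+\cup\overline{\mathcal D}_- .$$
Let $K_0$ be admissible, and put $K_m=T^sf^m(K_0)$ for $m\geq 1$. These curves are admissible and converge to $\lambda'$.

We finish with the limiting argument of Kobayashi, Luo and Hempel (see [Ko, He]). Suppose that every $K_m$ is within distance $L=2g+1$ of $\mathcal D_+\cup\mathcal D_-$. Choose curves
$$K_m=\gamma_m^0,\ \gamma_m^1,\ \dots,\ \gamma_m^L\in\mathcal D_+\cup\mathcal D_-$$
with consecutive terms disjoint or equal. Along a subsequence, each $\gamma^a_m$ converges to some $\lambda^a\in\mathcal{PML}(F)$. Then $\lambda^0=\lambda'$, and $\iota(\lambda^a,\lambda^{a+1})=0$ by continuity.

Fact 2 also holds for $\lambda'$, so every $\lambda^a$ equals $\lambda'$. But $\lambda^L\in\overline{\mathcal D}_+\cup\overline{\mathcal D}_-$, a contradiction. ∎

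### 4.3. Genus and hyperbolicity

Let $K$ be as in Lemma 4.4, viewed as a knot in $S^3$. It bounds the Seifert surfaces $R_1$ and $R_2$.

Cutting $X$ along $R=R_1\cup R_2$ gives two handlebodies, which we identify with $H_\pm$. Under this identification,
$$\partial H_\pm=R_1\cup B_\pm\cup R_2,$$
where $B_\pm\subset\partial X$ is an annulus whose core corresponds to $K$.

The surface $R$ is incompressible in $X$, because no curve of $\mathcal D_\pm$ is disjoint from $K$. So each $R_i$ is $\pi_1$-injective, and $K$ is nontrivial.

We use the following case of a result of Scharlemann [Sc, Proposition 2.5].

> Let $Q$ be a connected, orientable, properly embedded incompressible surface with nonempty boundary in a handlebody of genus at least 2. Suppose that $Q$ is neither a disk nor boundary-parallel. Then every component of $\partial Q$ is within distance $1-\chi(Q)$, in the curve graph, of the boundary of an essential disk.

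By our choice of $K$, this gives:

$(*)$ *Let $Q\subset H_\pm$ be a connected, orientable, properly embedded incompressible surface with $1-2g\le\chi(Q)\le0$. If $\partial Q$ is nonempty and can be isotoped off $K$, then $Q$ is parallel to a subsurface $Q'$ of $\partial H_\pm$.*

**Lemma 4.5.** *The knot $K$ has genus $g$.*

*Proof.* Let $S\subset X$ be a Seifert surface of minimal genus whose boundary is the core of $B_+$. It is incompressible, and its genus is between $1$ and $g$. Isotope it rel boundary to minimize the number of curves of $S\cap R$.

Since $X$ is irreducible, these curves are essential in both surfaces. So the pieces into which they cut $S$ are incompressible in $H_\pm$, and none is a disk. Each piece $Q$ then satisfies $1-2g\le\chi(Q)\le0$, and $(*)$ applies to it.

If $S\cap R=\emptyset$, then $S$ is parallel to one of the two sides of $K$ in $\partial H_+$. So it has genus $g$.

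Otherwise, lift $S$ to $X_\infty$. The lifts of $R_1$ and $R_2$ cut $X_\infty$ into a line of blocks, which are alternately copies of $H_+$ and $H_-$. The lift of $S$ meets finitely many blocks, and at least two. Either the first or the last of them does not contain $\partial S$. A piece $Q$ in that block has its whole boundary in the interior of a single surface $R_i$.

The parallel subsurface $Q'$ is not contained in $R_i$. If it were, an isotopy across the product region between $Q$ and $Q'$ would reduce $S\cap R$. The set $\partial H_\pm\setminus\operatorname{int}R_i$ is connected and misses $\partial Q'$, so it must lie in $Q'$. This set has genus $g$. Therefore $Q\cong Q'$ has genus at least $g$, and so does $S$. ∎

**Lemma 4.6.** *The knot $K$ is hyperbolic.*

*Proof.* By Thurston [Th], it suffices to show that every incompressible torus in $X$ is boundary-parallel and that $K$ is not a torus knot.

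Let $W\subset X$ be an incompressible torus, isotoped to meet $R$ minimally. It does meet $R$, since handlebodies have free fundamental group. The curves of $W\cap R$ are essential in both surfaces, so they cut $W$ into incompressible annuli.

By $(*)$, each such annulus $Q\subset H_\pm$ is parallel to an annulus $Q'\subset\partial H_\pm$. By minimality, $Q'$ is not contained in $R$. Hence $Q'$ contains $B_\pm$. Since $K$ is essential in $F$, the annulus $Q'$ is the union of $B_\pm$, a collar of $\partial R_1$ and a collar of $\partial R_2$.

The product regions in $H_+$ all contain $B_+$, so they are nested. Let $Q_+$ be the annulus with the smallest region, and define $Q_-\subset H_-$ in the same way. Both are bounded by the curve of $W\cap R_1$ nearest to $\partial R_1$ and the curve of $W\cap R_2$ nearest to $\partial R_2$. Hence $W=Q_+\cup Q_-$. The two regions are products between $Q_\pm$ and $B_\pm$, and they join along the collars to form a product between $W$ and $\partial X$. So $W$ is boundary-parallel.

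Now apply Proposition 3.1 to the trivial one-dimensional representation, with $P=1$. Its Wada invariant is $\Delta_K(t)/(1-t)$, where $\Delta_K$ is the Alexander polynomial. We obtain
$$\deg\Delta_K\le2g-2j(n-1)<2g .$$
A torus knot of genus $g$ has $\deg\Delta_K=2g$. By Lemma 4.5, $K$ is not a torus knot. ∎

This proves Theorem 4.1.

## 5. Proofs of the main theorems

Let $K$ be the knot of Theorem 4.1, so that $k_1-k_2=2nj$. Take the base point $p$ in $A\cap R_1$. Let $\rho_0$ be either lift of the holonomy.

**Lemma 5.1.** *There is a matrix $C\in GL(2,\mathbb C)$ with $\rho_0\circ\sigma_*=C\rho_0C^{-1}$ whose eigenvalues are $1$ and a primitive $n$-th root of unity $\omega$.*

*Proof.* The map $\sigma$ preserves orientation. By Mostow–Prasad rigidity, there are $C\in GL(2,\mathbb C)$ and a homomorphism $\varepsilon:\pi\to\{\pm1\}$ with
$$\rho_0\circ\sigma_*=\varepsilon\, C\rho_0C^{-1}.$$
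The element $\sigma_*\mu$ is conjugate to $\mu$, and $\operatorname{tr}\rho_0(\mu)=\pm2\neq0$. So $\varepsilon(\mu)=1$. Since $\mu$ normally generates $\pi$, the homomorphism $\varepsilon$ is trivial.

Since $\sigma_*^n=\mathrm{id}$ and $\rho_0$ is irreducible, $C^n$ is scalar. So $C$ is diagonalizable, and after rescaling its eigenvalues are $1$ and $\omega$ with $\omega^n=1$.

Suppose that $\omega^a=1$ for some $0<a<n$. Then $\sigma_*^a=\mathrm{id}$, because $\rho_0$ is faithful. Since $\pi_1(R_1,p)$ injects into $\pi$, the map $\sigma^a$ acts trivially on $H_1(R_1;\mathbb Q)$. Its Lefschetz number on $R_1$ is then $1-2g<0$. But computing with the triangulation in the proof of Proposition 3.1 gives Lefschetz number $k_1>0$. This contradiction shows that $\omega$ is primitive. ∎

### Proof of Theorem B for $\rho=\rho_N$

The matrix $P_N=\mathrm{Sym}^{N-1}C$ satisfies (4) for $\rho_N$. Its eigenvalues are $1,\omega,\dots,\omega^{N-1}$. So $r$ of the $n$-th roots of unity have multiplicity $(N-r)/n+1$, and the other $n-r$ have multiplicity $(N-r)/n$. Thus
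$$\sum_\zeta\Big|m_\zeta-\frac Nn\Big|=r\cdot\frac{n-r}n+(n-r)\cdot\frac rn=\frac{2r(n-r)}n .$$
Since $(k_1-k_2)/2=nj$, Proposition 3.1 gives (2). ∎

The case $n=3$, $N=2$ of what we have just proved already disproves the genus conjecture.

### Proof of Theorem B on the whole component

We use a theorem of Menal-Ferrer and Porti [MP], which for $N=2$ goes back to Thurston.

> Near the character of $\rho_N$, the first $N-1$ elementary symmetric functions of the eigenvalues of $\rho(\mu)$ are local holomorphic coordinates on the $SL(N,\mathbb C)$-character variety of $\pi$.

The representation $\rho_N$ is irreducible, because $\rho_0(\pi)$ is Zariski dense in $SL(2,\mathbb C)$. Let $\rho$ be close to $\rho_N$ in the classical topology. Then $\rho$ is also irreducible.

The characters of $\rho$ and $\rho\circ\sigma_*$ are both close to that of $\rho_N$. They have the same local coordinates, because $\sigma_*\mu$ is conjugate to $\mu$. So they are equal, and $\rho\circ\sigma_*$ is conjugate to $\rho$.

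By Schur's lemma, the matrices $P$ that solve the linear system
$$\rho(\sigma_*\gamma)P=P\rho(\gamma)\qquad(\gamma\text{ in a finite generating set of }\pi)$$
form a line. The system therefore has constant rank near $\rho_N$. So we can choose an invertible solution $P_\rho$ that depends continuously on $\rho$ and equals $P_N$ at $\rho_N$.

The matrix $P_\rho^n$ commutes with $\rho(\pi)$, so it is a scalar close to $1$. Dividing $P_\rho$ by the $n$-th root of this scalar that is near $1$, we arrange that $P_\rho^n=I$. The multiplicities
$$m_\zeta=\frac1n\sum_{a=0}^{n-1}\zeta^{-a}\operatorname{tr}P_\rho^a$$
are continuous and integer-valued, so they are constant near $\rho_N$.

By Proposition 3.1, inequality (2) holds on a classical neighbourhood of $\rho_N$. This neighbourhood meets each irreducible component containing $\rho_N$ in a nonempty classically open set, which is Zariski dense in that component. By Lemma 2.1, inequality (2) holds on the whole component. ∎

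### Proof of Theorem A

Given $g\ge6$, take
$$n=3,\qquad j=\lfloor g/6\rfloor,\qquad k=g-6j+1.$$
Formula (1) gives genus $6j+k-1=g$. For $N=2$ we have $r=2$, so (2) reads
$$\deg\Delta_{K,\rho}\le4g-2-4j .$$
Taking $\rho=\rho_0$ gives the bound for $\mathcal T_K$.

The characters of the representations covered by Theorem B include a dense subset of the canonical curve. The coefficients of the symmetrized polynomial are regular functions on that curve [DFJ, Theorem 1.5]. So the bound holds at every point of the curve. ∎

## 6. What is not proved

Conjecture 1.4 of [DFJ] has a second clause, that $\mathcal T_K$ is monic exactly when $K$ is fibered. Our knots are not fibered, since $\deg\Delta_K<2g$. We do not compute their leading coefficients, so we do not decide that clause.

The exponents $s$ and $m$ in Lemma 4.4 come from limiting arguments, so we obtain no bound on the crossing numbers of the examples. We also leave open whether the genus conjecture holds for knots of genus at most 5.
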